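\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, enumitem}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[skip=.5\baselineskip plus 2pt, indent=0pt]{parskip}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hh}{H}
\newcommand\rh{\widetilde{\hh}}
\newcommand\pH{{}^{\mathfrak p}\mathcal{H}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Field{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\bV{\mathbf{V}}
\newcommand\LL{\mathbb{L}}
\newcommand\WW{\mathbb{W}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
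\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\vspace{-40pt}The size of the top-degree cohomology of\\ congruence subgroups of mapping class groups\vspace{-15pt}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-30pt}
\begin{abstract}
\noindent
Let $\Mod_g(\ell)$ be the preimage in the genus-$g$ mapping class group of the level-$\ell$ principal congruence subgroup of $\Sp_{2g}(\Z)$. By a theorem of Harer, its rational cohomology vanishes above degree $4g-5$. We prove that as $\ell\to\infty$, the dimension of $\hh^{4g-5}(\Mod_g(\ell);\Q)$ is asymptotic to an explicit positive multiple of the index of $\Mod_g(\ell)$. For prime $\ell$ this exceeds the lower bound of Fullarton--Putman by a factor of order $\ell^{2g}$. We also prove that every Betti number of $\Mod_g(\ell)$, divided by the index, has a limit, and that this limit is nonzero exactly in degrees $3g-3,\dots,4g-5$.
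\end{abstract}

\setlength{\parskip}{0pt}
\tableofcontents
\setlength{\parskip}{.5\baselineskip}

\section{Introduction}

Fix $g\geq 2$, and let $\Mod_g$ be the mapping class group of a closed oriented surface of genus $g$. The action on first homology gives a surjection $\Mod_g\to\Sp_{2g}(\Z)$. For $\ell\geq 3$, set $G_\ell:=\Sp_{2g}(\Z/\ell\Z)$ and
\begin{equation*}
\Gamma_{2g}(\ell):=\ker(\Sp_{2g}(\Z)\to G_\ell),\qquad \Mod_g(\ell):=\ker(\Mod_g\to G_\ell).
\end{equation*}
Both subgroups have index $|G_\ell|$, which is comparable to $\ell^{2g^2+g}$. The \emph{level-$\ell$ mapping class group} $\Mod_g(\ell)$ is the fundamental group of the aspherical moduli space $\cM_g[\ell]$ of curves with a level-$\ell$ structure. This article asks how large its cohomology is, especially in the top degree.

For $\Gamma_{2g}(\ell)$ the top degree is $g^2$, and Borel--Serre \cite{BS73} identified the top cohomology with the coinvariants of the symplectic Steinberg module. These coinvariants map to the homology of the quotient of the Tits building. For prime $\ell$, Capovilla-Searle \cite{CS26} proved that this map is onto and computed the rank of its target. His work follows that of Lee--Szczarba \cite{LS76} and Miller--Patzt--Putman \cite{MPP21} on $\SL_n(\Z)$. See also Pal \cite{Pal26} and Miller--Pal--Patzt \cite{MPalP26}.

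For $\Mod_g(\ell)$ the building is replaced by the curve complex $\cC_g$. Harer \cite{Har86} proved that the top degree is $4g-5$ and that
\begin{equation}\label{eq:harer}
\hh^{4g-5}(\Mod_g(\ell);\Q)\cong\rh_{2g-2}(\cC_g;\Q)_{\Mod_g(\ell)}.
\end{equation}
The group $\Mod_g$ itself has no rational cohomology in this degree, by Church--Farb--Putman \cite{CFP12} and Morita--Sakasai--Suzuki \cite{MSS13}. Its congruence subgroups have a great deal.

\begin{theorem}\textup{\cite[Theorem A]{FP20}}\label{thm:FP}
If $p$ is a prime dividing $\ell$, then
\begin{equation*}
\dim\hh^{4g-5}(\Mod_g(\ell);\Q)\geq\frac{|\Sp_{2g}(\Field_p)|}{g\,(p^{2g}-1)}.
\end{equation*}
\end{theorem}

Brendle--Broaddus--Putman \cite{BBP} extended Fullarton--Putman's Theorem \ref{thm:FP} to surfaces with punctures and boundary. We know of no better lower bound for general $g$. For $\ell=p$ the bound has order $p^{2g^2-g}$, whereas counting cells gives an upper bound of order $p^{2g^2+g}$. We show that the upper bound has the correct order, and we find the leading constant.

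\begin{maintheorem}\label{thm:A}
For $g\geq2$,
\begin{equation}\label{eq:main}
\lim_{\ell\to\infty}\frac{\dim\hh^{4g-5}(\Mod_g(\ell);\Q)}{|\Sp_{2g}(\Z/\ell\Z)|}
=\frac{\bigl(1+\sqrt{7/5}\bigr)^g+\bigl(1-\sqrt{7/5}\bigr)^g}{g\cdot 24^{g}}.
\end{equation}
\end{maintheorem}

The right side of Equation \ref{eq:main} is the coefficient of $x^g$ in
\begin{equation}\label{eq:log}
-\log\Bigl(1-\frac{x}{12}-\frac{x^2}{1440}\Bigr).
\end{equation}
Here $-1/12$ and $-1/1440$ are the Euler characteristics of $\Sp_2(\Z)$ and $\Sp_4(\Z)$. The proof explains their appearance. Up to a lower order error, the top cohomology is assembled from products of the \emph{middle} cohomology groups $\hh^1(\Gamma_2(\ell);\Q)$ and $\hh^3(\Gamma_4(\ell);\Q)$, and a product with $k$ factors occurs $(k-1)!$ times.

Our second theorem treats all degrees. Let $c(n,k)$ be the number of permutations of $n$ letters with exactly $k$ cycles.

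\begin{maintheorem}\label{thm:B}
For $g\geq2$ and every $i$, the limit
\begin{equation*}
\beta_i(g):=\lim_{\ell\to\infty}\frac{\dim\hh^{i}(\Mod_g(\ell);\Q)}{|\Sp_{2g}(\Z/\ell\Z)|}
\end{equation*}
exists and is rational. It is nonzero if and only if $3g-3\leq i\leq 4g-5$. Moreover,
\begin{equation}\label{eq:lower}
\beta_{4g-5-r}(g)\geq\frac{(r+1)\,c(g-1,r+1)}{(g-1)!\;12^g}\qquad\text{for }1\leq r\leq g-2.
\end{equation}
\end{maintheorem}

This differs from the familiar pattern. The normalized Betti numbers of $\Gamma_{2g}(\ell)$ tend to zero outside the middle degree $g(g+1)/2$. Along a chain of finite index normal subgroups of $\Mod_g$ with trivial intersection, they tend to zero outside the middle degree $3g-3$, by work of Gromov \cite{Gro91}, McMullen \cite{McM00} and L\"uck \cite{Luc94}. The groups $\Mod_g(\ell)$ all contain the Torelli group, so the latter result does not apply to them. Theorem \ref{thm:B} says that they have the largest possible growth in every degree from the middle to the top. After subtracting $g$, these are the degrees in which Bestvina--Bux--Margalit \cite{BBM10} and Gaifullin \cite{Gai18} found infinitely generated homology in the Torelli group. We do not use their results.

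Theorems \ref{thm:A} and \ref{thm:B} rest on a statement about arbitrary families of abelian varieties. Let $\cA_g$ be the moduli stack of principally polarized abelian varieties. Given a morphism $Y\to\cA_g$, let $Y[\ell]$ be the cover of $Y$ that parametrizes level-$\ell$ structures. We write $\pH^i$ for perverse cohomology sheaves.

\begin{maintheorem}\label{thm:C}
Let $Y$ be a complex algebraic stack over $\cA_g$ such that $Y[\ell]$ is a variety for all $\ell\geq3$. Let $f\colon Y[3]\to\cA_g[3]$ be the induced map. Then for every $i$,
\begin{equation*}
\lim_{\ell\to\infty}\frac{\dim\hh^i_c(Y[\ell];\Q)}{|G_\ell|}=\frac{\chi\bigl(\cA_g[3],\pH^i(Rf_!\Q)\bigr)}{|G_3|}.
\end{equation*}
\end{maintheorem}

The idea behind Theorem \ref{thm:C} is due to Gromov \cite{Gro91}: hard Lefschetz makes cup product with a K\"ahler class injective below the middle degree, while a bounded primitive makes it vanish on $L^2$-cohomology. Eyssidieux \cite{Eys99} applied this idea to variations of Hodge structure on compact manifolds. For perverse sheaves on abelian varieties, the analogous statement is the generic vanishing theorem; see Kr\"amer--Weissauer \cite{KW15} and Bhatt--Schnell--Scholze \cite{BSS18}. We need a version for singular sheaves on a noncompact space, and we give a direct proof on the finite covers. We then apply it to the Torelli map $\cM_g\to\cA_g$, and locate the relevant perverse sheaves using the curves of compact type.

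Equation \ref{eq:harer} gives a map analogous to the one studied in \cite{LS76, MPP21, CS26}. It turns out to detect almost none of the top cohomology.

\begin{maincorollary}\label{cor:D}
For $g\geq2$, the proportion of the dimension of $\hh^{4g-5}(\Mod_g(\ell);\Q)$ taken up by the kernel of
\begin{equation*}
\hh^{4g-5}(\Mod_g(\ell);\Q)\longrightarrow\rh_{2g-2}(|\cC_g|/\Mod_g(\ell);\Q)
\end{equation*}
tends to $1$ as $\ell\to\infty$.
\end{maincorollary}

\begin{remark}
These results are asymptotic. We do not compute the top cohomology at any fixed level, and we give no rate of convergence. We have a closed formula for the nonzero $\beta_i(g)$ only when $i=4g-5$ or $g\leq3$.
\end{remark}

\section{Preliminaries}

Varieties are complex and may be reducible. Cohomology has rational coefficients unless a sheaf is displayed. The functors $f_*$, $f_!$ and $f^!$ are derived.

\subsection{Level covers}

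Set $\Gamma=\Sp_{2g}(\Z)$ and let $\mathbb{H}_g$ be the Siegel upper half space. Then $\cA_g=[\Gamma\backslash\mathbb{H}_g]$. For $\ell\geq3$, the quotient $\cA_g[\ell]=\Gamma_{2g}(\ell)\backslash\mathbb{H}_g$ is a smooth quasi-projective variety and a $G_\ell$-torsor over $\cA_g$. For $Y\to\cA_g$ we have $Y[\ell]=Y\times_{\cA_g}\cA_g[\ell]$. We abbreviate
\begin{equation*}
A:=\cA_g[3].
\end{equation*}
So $A[\ell]$ is a $G_\ell$-torsor over $A$ and a $G_3$-torsor over $\cA_g[\ell]$. It may be disconnected. A sheaf on $A$ and its pullback to $A[\ell]$ are given the same name.

\begin{definition}
A sequence of vector spaces $(N_\ell)_{\ell\geq3}$ is \emph{negligible} if $\dim N_\ell/|G_\ell|\to0$.
\end{definition}

Let $\lambda\in\hh^2(\cA_g)=\hh^2(\Gamma)$ be the first Chern class of the Hodge bundle. We use two classical facts about it.
\begin{itemize}[nosep]
\item The class $\lambda$ extends to an ample class on the Satake compactification of $A[\ell]$.
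\item A nonzero multiple of $\lambda$ is represented by a \emph{bounded} homogeneous cocycle $\tau\colon\Gamma^3\to\Z$, namely Meyer's signature cocycle \cite{Mey73, Ati87}.
\end{itemize}

Each nontrivial element of $\Gamma$ lies in only finitely many of the groups $\Gamma_{2g}(\ell)$. So L\"uck's approximation theorem applies. We use it in the form that does not require the subgroups to be nested.

\begin{theorem}\textup{\cite{Luc94, ES05}}\label{thm:luck}
Let $\Phi$ be a finite matrix over $\Z[\Gamma]$. Let $\Phi_\ell$ and $\Phi_{(2)}$ be the operators it induces on powers of $\Q[G_\ell]$ and of the Hilbert space of square-summable functions on $\Gamma$. Then $\dim\ker\Phi_\ell/|G_\ell|$ converges to the von Neumann dimension $\dim_\Gamma\ker\Phi_{(2)}$.
\end{theorem}

\subsection{Perverse sheaves and Hodge modules}

We use perverse sheaves \cite{BBD82} and Saito's mixed Hodge modules. Pure Hodge modules are always polarizable. Those of a given weight form a semisimple category, and there is no nonzero map between two of different weights.

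\begin{theorem}\textup{\cite{Sai88, Sai90}}\label{thm:saito}
Let $B$ be a quasi-projective variety.
\begin{enumerate}[nosep, label=\textup{(\alph*)}]
\item If $Z$ is smooth and $f\colon Z\to B$ is projective, then $f_*\Q_Z\cong\bigoplus_a\pH^a(f_*\Q_Z)[-a]$ in the derived category of mixed Hodge modules. The module $\pH^a(f_*\Q_Z)$ is pure of weight $a$, and its underlying perverse sheaf is semisimple.
\item Let $\cP$ be a pure Hodge module on $B$, let $j\colon B\to\overline B$ be an open embedding into a projective variety, and let $\eta$ be an ample class. For $k\geq0$, the map $\eta^k\colon\hh^{-k}(\overline B;j_{!*}\cP)\to\hh^{k}(\overline B;j_{!*}\cP)$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{definition}
A perverse sheaf on $A$ is \emph{geometric} if each of its composition factors is a summand of some $\pH^a(f_*\Q_Z)$, with $Z$ smooth and connected and $f\colon Z\to A$ projective.
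\end{definition}

Geometric perverse sheaves are closed under subquotients and extensions.

\begin{lemma}\label{lem:geometric}
If $Y$ is a variety and $f\colon Y\to A$ is a morphism, then every $\pH^i(f_!\Q_Y)$ is geometric.
\end{lemma}

\begin{proof}
We induct on $\dim Y$. Choose a smooth affine open $U\subset Y$ with $\dim(Y\setminus U)<\dim Y$. By resolution of singularities, $U$ is dense and open in a smooth variety $Z$ to which $f|_U$ extends as a projective morphism. The claim holds for $Z$ by definition, and for $Z\setminus U$ and $Y\setminus U$ by induction. The long exact sequence of the pair $(Z,Z\setminus U)$ gives it for $U$. That of $(Y,Y\setminus U)$ then gives it for $Y$.
\end{proof}

For a perverse sheaf $\cP$ on a variety $B$, set $\chi(B,\cP)=\sum_k(-1)^k\dim\hh^k_c(B;\cP)$. This is additive in short exact sequences. Pullback along a finite \'etale cover multiplies it by the degree, as one sees from a triangulation adapted to $\cP$. We write $\chi(\cP)$ when $B=A$.

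\section{Level covers of families of abelian varieties}

This section proves Theorem \ref{thm:C}. In the first two subsections, $Z$ is a smooth connected variety and $f\colon Z\to A$ is a projective morphism.

\subsection{Cup product with the Hodge class}

\begin{lemma}\label{lem:cup}
Cup product with $\lambda$ has negligible image on $\hh^*(Z[\ell])$ and on $\hh^*_c(Z[\ell])$.
\end{lemma}

\begin{proof}
By Poincar\'e duality it suffices to treat $\hh^*$. Replace $Z$ by a homotopy equivalent finite simplicial complex with ordered vertices. Let $\widetilde Z\to Z$ be the principal $\Gamma$-bundle pulled back from $\mathbb{H}_g\to\cA_g$, so that $Z[\ell]=\Gamma_{2g}(\ell)\backslash\widetilde Z$. Choose a $\Gamma$-equivariant map $\gamma$ from the vertices of $\widetilde Z$ to $\Gamma$. Define cochains on $\widetilde Z$ by
\begin{equation*}
c(v_0,v_1,v_2)=\tau\bigl(\gamma(v_0),\gamma(v_1),\gamma(v_2)\bigr),\qquad b(v_0,v_1)=\tau\bigl(1,\gamma(v_0),\gamma(v_1)\bigr).
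\end{equation*}
The cochain $c$ is invariant, and it descends to a cocycle on $Z$ that represents a nonzero multiple of $\lambda$. The cochain $b$ is not invariant, but it is bounded. The cocycle identity for $\tau$ gives $\delta b=c$.

Fix $i$ and consider the operator on cochains
\begin{equation*}
\Phi\colon C^i\oplus C^{i+1}\to C^{i+1}\oplus C^{i+2},\qquad\Phi(x,y)=(\delta x,\;c\cup x+\delta y).
\end{equation*}
Like the coboundary maps $\delta^i$ and $\delta^{i+1}$, it is given by a matrix over $\Z[\Gamma]$. On $Z[\ell]$, the projection $(x,y)\mapsto x$ maps $\ker\Phi$ onto the space of cocycles $x$ for which $c\cup x$ is exact. The kernel of this projection is $\ker\delta^{i+1}$. Hence the rank of cup product with $\lambda$ on $\hh^i(Z[\ell])$ is
\begin{equation}\label{eq:rank}
\dim\ker\delta^i+\dim\ker\delta^{i+1}-\dim\ker\Phi.
\end{equation}
Divide by $|G_\ell|$. By Theorem \ref{thm:luck}, the limit is the same expression formed with von Neumann dimensions and square-summable cochains on $\widetilde Z$.

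Let $x$ be a square-summable cocycle. Since $b$ is bounded and $\widetilde Z$ is uniformly locally finite, $b\cup x$ is square-summable. Also $\delta(b\cup x)=c\cup x$, so $(x,-b\cup x)\in\ker\Phi$. We therefore have a short exact sequence of Hilbert $\Gamma$-modules
\begin{equation*}
0\to\ker\delta^{i+1}\to\ker\Phi\to\ker\delta^i\to0.
\end{equation*}
Von Neumann dimension is additive, so the limit is zero.
\end{proof}

\subsection{Cohomology at infinity}

\begin{lemma}\label{lem:infinity}
The map $\hh^*_c(Z[\ell])\to\hh^*(Z[\ell])$ has negligible kernel and cokernel.
\end{lemma}

\begin{proof}
Choose an open embedding $j\colon Z\to\overline Z$ into a smooth projective variety such that $D=\overline Z\setminus Z$ is a simple normal crossings divisor. Let $\LL_\ell$ be the local system on $Z$ with fiber $\Q[G_\ell]$ associated to $Z[\ell]$. The cone of the map is computed by $\hh^*(D;j_*\LL_\ell|_D)$, so we show that this is negligible.

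We first check that the monodromy in $\Gamma$ around each component of $D$ has infinite order. Take a small punctured disc transverse to that component. If the monodromy had finite order, then a finite cover of the punctured disc would lift to $\mathbb{H}_g$. Since $\mathbb{H}_g$ is isomorphic to a bounded convex domain, the lift would extend across the puncture with values in $\mathbb{H}_g$. The image of the punctured disc would then converge in $A$. This contradicts the properness of $f$, because the disc leaves every compact subset of $Z$.

Let $o_\ell$ be the smallest order in $G_\ell$ of one of these finitely many monodromies. It follows that $o_\ell\to\infty$.

Suppose that $x\in D$ lies on $k$ components. The stalk of $j_*\LL_\ell$ at $x$ has cohomology $\hh^*(\Z^k;\Q[G_\ell])$, where the local fundamental group $\Z^k$ acts through a subgroup $F\leq G_\ell$ of order at least $o_\ell$. By Shapiro's lemma this has total dimension $2^k|G_\ell|/|F|\leq2^{\dim Z}|G_\ell|/o_\ell$. The cohomology sheaves of $j_*\LL_\ell|_D$ are constructible for a finite triangulation of $D$ that does not depend on $\ell$. Thus $\hh^*(D;j_*\LL_\ell|_D)$ has dimension $O(|G_\ell|/o_\ell)$.
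\end{proof}

\subsection{Concentration in the middle degree}

\begin{proposition}\label{prop:vanishing}
Let $\cP$ be a geometric perverse sheaf on $A$. Then $\hh^k_c(A[\ell];\cP)$ is negligible for $k\neq0$. Consequently $\chi(\cP)\geq0$.
\end{proposition}

\begin{proof}
The first assertion passes to summands and to extensions. So we may assume that $\cP=\pH^a(f_*\Q_Z)$, with $Z$ and $f$ as above. By Theorem \ref{thm:saito}(a), the groups $\hh^k_c(A[\ell];\cP)$ and $\hh^k(A[\ell];\cP)$ are direct summands of $\hh^{k+a}_c(Z[\ell])$ and $\hh^{k+a}(Z[\ell])$. The splitting comes from the derived category of $A$, so it respects cup product with $\lambda$ and the map from $\hh_c^*$ to $\hh^*$. Lemmas \ref{lem:cup} and \ref{lem:infinity} therefore give:
\begin{enumerate}[nosep, label=(\roman*)]
\item cup product with $\lambda$ has negligible image on $\hh^*_c(A[\ell];\cP)$;
\item the map $\kappa\colon\hh^*_c(A[\ell];\cP)\to\hh^*(A[\ell];\cP)$ has negligible kernel and cokernel.
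\end{enumerate}

Let $k>0$, and let $j\colon A[\ell]\to\overline{A[\ell]}$ be the Satake compactification. The map $\kappa$ factors $\lambda$-linearly as
\begin{equation*}
\hh^{-k}_c(A[\ell];\cP)\to\hh^{-k}\bigl(\overline{A[\ell]};j_{!*}\cP\bigr)\to\hh^{-k}(A[\ell];\cP).
\end{equation*}
By Theorem \ref{thm:saito}(b), cup product with $\lambda$ is injective on the middle group. So a class in $\hh^{-k}_c(A[\ell];\cP)$ that is killed by $\lambda$ lies in $\ker\kappa$. By (i) and (ii), both the image and the kernel of $\lambda$ on $\hh^{-k}_c(A[\ell];\cP)$ are negligible. Hence this group is negligible. By (ii), so is $\hh^{-k}(A[\ell];\cP)$.

The Verdier dual of $\cP$ is $\cP'=\pH^{2\dim Z-a}(f_*\Q_Z)$. The group $\hh^k_c(A[\ell];\cP)$ is dual to $\hh^{-k}(A[\ell];\cP')$, which is negligible by what we just proved. This gives the first assertion.

Finally, $\chi(A[\ell],\cP)=|G_\ell|\,\chi(\cP)$. So $\chi(\cP)$ is the limit of the nonnegative numbers $\dim\hh^0_c(A[\ell];\cP)/|G_\ell|$.
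\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f_\ell\colon Y[\ell]\to\cA_g[\ell]$ be the induced map, and set $\cQ^i_\ell=\pH^i(f_{\ell!}\Q)$. By base change, $\cQ^i_\ell$ and $\cQ^i_3$ have the same pullback to $A[\ell]$. This has two consequences.

First, $\hh^k_c(\cA_g[\ell];\cQ^i_\ell)$ is the space of $G_3$-invariants in $\hh^k_c(A[\ell];\cQ^i_3)$. By Lemma \ref{lem:geometric} and Proposition \ref{prop:vanishing}, it is negligible for $k\neq0$. Second,
\begin{equation*}
|G_3|\,\chi(\cA_g[\ell],\cQ^i_\ell)=\chi(A[\ell],\cQ^i_3)=|G_\ell|\,\chi(\cQ^i_3).
\end{equation*}
So $\dim\hh^0_c(\cA_g[\ell];\cQ^i_\ell)/|G_\ell|$ tends to $\chi(\cQ_3^i)/|G_3|$. Now consider the spectral sequence
\begin{equation*}
E_2^{k,i}=\hh^k_c(\cA_g[\ell];\cQ^i_\ell)\Longrightarrow\hh^{k+i}_c(Y[\ell]).
\end{equation*}
Its nonzero terms lie in a bounded region independent of $\ell$, and they are negligible outside the column $k=0$. Every differential has its source or its target outside that column. The theorem follows.
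\end{proof}

\section{Complexes of trees}

We next compute the cohomology of a complex that will arise from the boundary of the moduli space. The answer is a variant of the classical computation for spaces of trees; compare Robinson--Whitehouse \cite{RW96}.

\begin{definition}
Let $I$ be a nonempty finite set. An \emph{$I$-tree} is a finite tree with a map from $I$ to its vertices, such that every vertex outside the image has valence at least $3$. An \emph{$I$-tree with a leg} is defined in the same way, except that one vertex carries an extra half-edge. The leg counts towards valence, but it is not an edge. A tree is \emph{separated} if the map from $I$ is injective.
\end{definition}

Let $e(T)$ be the number of edges of $T$, and let $\det(T)$ be the top exterior power of the vector space with basis the edges of $T$. Let $\widehat C^e(I)$ be the sum of the lines $\det(T)$ over the isomorphism classes of $I$-trees with $e$ edges. These form a cochain complex, whose differential is dual to contracting an edge. The separated trees span a subcomplex $C(I)$. Define $\widehat C_{\mathrm{leg}}(I)$ and $C_{\mathrm{leg}}(I)$ in the same way using trees with a leg.

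\begin{lemma}\label{lem:trees}
Let $|I|=k$. The complexes $C(I)$ and $C_{\mathrm{leg}}(I)$ vanish in degrees below $k-1$. The cohomology of each is concentrated in degree $k-1$, where it has dimension $(k-1)!$.
\end{lemma}

\begin{proof}
A separated tree has at least $k$ vertices, which gives the first claim. For the second we induct on $k$. When $k=1$ the only tree is a single vertex. Assume that $k\geq2$.

An edge of an $I$-tree splits $I$ into two nonempty parts. By the splits-equivalence theorem \cite[Theorem 3.1.4]{SS03}, this identifies $I$-trees with sets of pairwise compatible splits. Here two splits are compatible if a part of one is disjoint from a part of the other. Likewise, an edge of a tree with a leg determines the proper nonempty subset of $I$ on its far side from the leg. This identifies such trees with sets of subsets that are pairwise nested or disjoint.

In either case, the complex $\widehat C$ of all trees is the augmented cochain complex of a simplicial complex, shifted by one degree. The split that isolates a chosen element of $I$ is compatible with every other. So the simplicial complex is a cone, and $\widehat C$ is acyclic.

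Filter $\widehat C$ by the number of vertices in the image of $I$. The associated graded complex is the sum of the complexes $C(\pi)$, respectively $C_{\mathrm{leg}}(\pi)$, where $\pi$ runs over the partitions of $I$, viewed as sets of blocks. The partition into singletons gives the subcomplex $C$ of separated trees. By induction, $\widehat C/C$ has cohomology only in degrees at most $k-2$. Since $\widehat C$ is acyclic, $C$ has cohomology only in degrees at most $k-1$, and hence only in degree $k-1$.

Let $d_k$ be the dimension of this cohomology group. Taking Euler characteristics gives $\sum_\pi(-1)^{|\pi|-1}d_{|\pi|}=0$. Together with $d_1=1$, these equations determine the $d_k$. They are solved by $d_k=(k-1)!$, as one sees by expanding $\log(1+(e^x-1))=x$.
\end{proof}

\section{Perverse cohomology of the Torelli map}

\subsection{Curves of compact type}

Let $\cM_g^{\mathrm{ct}}$ be the moduli stack of stable curves whose dual graph is a tree. Taking Jacobians gives a proper morphism $\cM_g^{\mathrm{ct}}\to\cA_g$. We pass to level $3$, which removes all automorphisms. Set $X=\cM_g^{\mathrm{ct}}[3]$. This is a smooth quasi-projective variety of dimension $3g-3$, and the Torelli map
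\begin{equation*}
t\colon X\to A
\end{equation*}
is projective. Let $j\colon\cM_g[3]\to X$ be the open embedding. By Theorem \ref{thm:C}, the object we need to understand is
\begin{equation*}
K:=t_*j_!\Q.
\end{equation*}
We recall the structure of the boundary of $X$; see \cite{ACG11} for background.

Let $V=\Field_3^{2g}$ with its symplectic form. A \emph{splitting} is an unordered set $\bV=\{V_1,\dots,V_k\}$ of nonzero symplectic subspaces whose orthogonal direct sum is $V$. The \emph{genus} of $V_i$ is $g_i=\frac12\dim V_i$. Taking products of abelian varieties gives a closed embedding
\begin{equation*}
P_\bV:=\cA_{g_1}[3]\times\dots\times\cA_{g_k}[3]\hookrightarrow A.
\end{equation*}
A principally polarized abelian variety has a unique decomposition into indecomposable factors. So each point of $A$ has a \emph{canonical splitting}.

A point of $X$ is a curve $C$ with a symplectic identification of $V$ with $\hh_1(C;\Field_3)$. The latter is the sum of the homology groups of the components of $C$. The components of positive genus give a splitting $\bV$, and the dual graph of $C$ is a separated $\bV$-tree $T$. We write $\bV(T)=\bV$. Since the Jacobian of a smooth curve is indecomposable, $\bV(T)$ is the canonical splitting of $t(C)$.

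Let $X_T^\circ\subset X$ be the locus of curves with tree $T$, and let $X_T$ be its closure. Distinct nodes of a curve cut $V$ into distinct pairs of subspaces. It follows that $X\setminus\cM_g[3]$ is a simple normal crossings divisor, whose closed strata are the $X_T$. The stratum $X_T$ has codimension $e(T)$, and
\begin{equation}\label{eq:stratum}
X_T\cong\prod_{v}\cM^{\mathrm{ct}}_{g_v,n_v}[3],
\end{equation}
where $g_v$ and $n_v$ are the genus and valence of the vertex $v$. A tree $T'$ is a \emph{degeneration} of $T$ if $X_{T'}\subset X_T$. We allow $T'=T$.

Set $J_T=t(X_T)$. Put $m(1)=1$ and $m(h)=3h-3$ for $h\geq2$. The Torelli theorem gives the following facts, where $g_1,\dots,g_k$ are the genera of $\bV(T)$.
\begin{enumerate}[nosep, label=(T\arabic*)]
\item The dimension of $J_T$ is $m(T):=\sum_im(g_i)$. Every nonempty fiber of $X_T^\circ\to J_T$ has dimension $\dim X_T-m(T)$.
\item If every $g_i\leq2$, then $J_T=P_{\bV(T)}$ and $X_T\to J_T$ has connected fibers.
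\item If every $g_i=1$, then $X_T\to J_T$ is smooth and projective.
\end{enumerate}

\subsection{A spectral sequence}

The sheaf $j_!\Q$ is resolved by the complex whose $e$-th term is the sum of the sheaves $\Q_{X_T}\otimes\det(T)$ with $e(T)=e$. Applying $t_*$ gives the weight spectral sequence of mixed Hodge modules
\begin{equation}\label{eq:ss}
E_1^{e,a}=\bigoplus_{e(T)=e}\pH^a(t_*\Q_{X_T})\otimes\det(T)\Longrightarrow\pH^{e+a}(K).
\end{equation}
The differential $d_1$ is the signed sum of the restriction maps. By Theorem \ref{thm:saito}(a), $E_1^{e,a}$ is pure of weight $a$. So the spectral sequence degenerates at $E_2$, and each row $E_1^{\bullet,a}$ is a direct sum of isotypic complexes. In particular, $\pH^n(K)$ has a filtration with graded pieces $E_2^{e,n-e}$.

\begin{lemma}\label{lem:support}
Let $\cP$ be a simple summand of $\pH^a(t_*\Q_{X_T})$, let $S$ be its support, and let $s=\dim S$. There is a degeneration $T'$ of $T$ such that $S\subset J_{T'}$ and
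\begin{equation}\label{eq:support}
a\geq s+2\bigl(e(T')-e(T)\bigr)+2\bigl(m(T')-s\bigr).
\end{equation}
In particular $a\geq s$, and equality forces $S=J_T$.
\end{lemma}

\begin{proof}
Choose a smooth dense open $S^\circ\subset S$ on which $\cP$ is a shifted local system $\LL[s]$. Shrink it so that it is disjoint from every $J_{T'}$ that does not contain $S$. Set $F=X_T\cap t^{-1}(S^\circ)$, and let $c$ be the codimension of $F$ in $X_T$.

The variety $F$ is the union of its intersections with the strata $X^\circ_{T'}$, where $T'$ is a degeneration of $T$ and $S\subset J_{T'}$. By (T1), such an intersection has dimension at most $s+\dim X_{T'}-m(T')$. So for some such $T'$,
\begin{equation*}
c\geq\bigl(e(T')-e(T)\bigr)+\bigl(m(T')-s\bigr).
\end{equation*}

Let $i\colon S^\circ\to A$ and $\iota\colon F\to X_T$ be the inclusions. By Theorem \ref{thm:saito}(a), $\cP[-a]$ is a summand of $t_*\Q_{X_T}$. Hence $\LL[s-a]$ is a summand of $i^!t_*\Q_{X_T}\cong t_*\iota^!\Q_{X_T}$. Since $X_T$ is smooth, $\iota^!\Q_{X_T}$ has cohomology sheaves only in degrees at least $2c$. The same is then true of its pushforward, so $a-s\geq2c$. This proves Equation \ref{eq:support}. If $a=s$, then both of the other terms vanish, so $T'=T$ and $S=J_T$.
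\end{proof}

\subsection{The lowest perverse degree}

Call a splitting \emph{small} if all of its members have genus $1$ or $2$. For any splitting $\bV$, let $\cP_\bV$ be the simple perverse sheaf $\Q_{P_\bV}[\dim P_\bV]$.

\begin{proposition}\label{prop:lowest}
The sheaf $\pH^n(K)$ vanishes unless $2g-1\leq n\leq3g-3$. The composition factors of $\pH^{2g-1}(K)$ are the sheaves $\cP_\bV$ with $\bV$ small, and $\cP_\bV$ occurs $(|\bV|-1)!$ times.
\end{proposition}

\begin{proof}
The map $\cM_g[3]\to A$ is quasi-finite. So $K$ is a sheaf in degree $0$ whose support has dimension $3g-3$. This gives the vanishing for $n>3g-3$.

Now let $\cP$ be a simple summand of $\pH^a(t_*\Q_{X_T})$, and take $S$, $s$ and $T'$ as in Lemma \ref{lem:support}. Let $g_1,\dots,g_k$ be the genera of $\bV(T')$. Equation \ref{eq:support} can be rewritten as
\begin{equation*}
a+e(T)\geq m(T')+e(T')+\bigl(e(T')-e(T)\bigr)+\bigl(m(T')-s\bigr).
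\end{equation*}
The last two terms are nonnegative. We have $e(T')\geq k-1$. We also have $m(h)+1\geq2h$, with equality exactly when $h\leq2$. Therefore
\begin{equation*}
a+e(T)\geq\sum_{i=1}^k\bigl(m(g_i)+1\bigr)-1\geq2g-1.
\end{equation*}
By Equation \ref{eq:ss}, $\pH^n(K)=0$ for $n<2g-1$.

Suppose that $a+e(T)=2g-1$. Then equality holds at every step. So $T'=T$, the splitting $\bV=\bV(T)$ is small, $e(T)=|\bV|-1$, $S=J_T=P_\bV$, and $a=\dim P_\bV$. Over a dense open subset of $P_\bV$, the sheaf $\pH^{a}(t_*\Q_{X_T})$ is the local system of zeroth cohomology groups of the fibers, shifted by $a$. By (T2) this local system is $\Q$. Thus $\cP=\cP_\bV$. We conclude that the terms of total degree $2g-1$ in Equation \ref{eq:ss} are sums of sheaves $\cP_\bV$ with $\bV$ small, and that $\cP_\bV$ occurs among them only in the row $a=\dim P_\bV$.

Fix a small $\bV$ and set $s=\dim P_\bV$. We determine the $\cP_\bV$-isotypic part of the row $E_1^{\bullet,s}$. If $\cP_\bV$ occurs in $\pH^s(t_*\Q_{X_T})$, then $J_T=P_\bV$ by the last assertion of Lemma \ref{lem:support}. Comparing the canonical splittings of general points gives $\bV(T)=\bV$. Conversely, if $\bV(T)=\bV$, then $\cP_\bV$ occurs exactly once by (T2). Over a general point of $P_\bV$, the restriction maps between these copies are the identity maps between the zeroth cohomology groups of connected fibers.

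So the isotypic part is $\cP_\bV\otimes C(\bV)$. By Lemma \ref{lem:trees}, its cohomology consists of $(|\bV|-1)!$ copies of $\cP_\bV$ in degree $e=|\bV|-1$. Their total degree is $s+|\bV|-1=2g-1$.
\end{proof}

\subsection{The remaining perverse degrees}

Fix $1\leq r\leq g-2$ and a splitting $\bV$ into $g$ subspaces of genus $1$. Choose one member $V_0$ of $\bV$ and call it the \emph{root}. Set $P=P_\bV$, which is a product of $g$ modular curves. Let $\mathcal{E}\to P$ be the universal elliptic curve of the root factor, and let $\WW$ be the variation of Hodge structure formed by the first cohomology groups of its fibers. Define
\begin{equation*}
\cS=\cS(\bV,V_0,r):=(\Sym^r\WW)[g].
\end{equation*}
This is a simple Hodge module of weight $g+r$ with support $P$. The fibers of $\Sym^r\WW$ have a nonzero part of Hodge type $(r,0)$, and this is the property we will exploit.

\begin{lemma}\label{lem:coniveau}
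If $\cS$ is a summand of $\pH^{g+r}(t_*\Q_{X_T})$, then $\bV(T)=\bV$.
\end{lemma}

\begin{proof}
Let $i\colon P\to A$ be the inclusion. By Theorem \ref{thm:saito}(a), $(\Sym^r\WW)[-r]$ is a summand of $i^!t_*\Q_{X_T}$ in the derived category of mixed Hodge modules.

Every point of $P$ has canonical splitting $\bV$. So $X_T\cap t^{-1}(P)$ is the union of the strata $X_{T'}^\circ$, where $T'$ is a degeneration of $T$ with $\bV(T')=\bV$. Suppose that $\bV(T)\neq\bV$. Then each of these smooth strata has some codimension $c\geq1$ in $X_T$. By base change and purity, $i^!t_*\Q_{X_T}$ is an iterated extension of the complexes
\begin{equation*}
(t|_{X_{T'}^\circ})_*\Q(-c)[-2c].
\end{equation*}
At a general point of $P$, the stalk cohomology of such a complex is the cohomology of a smooth variety, twisted by $\Q(-c)$. Its Hodge types $(p,q)$ all satisfy $p,q\geq1$. The same is then true of $i^!t_*\Q_{X_T}$, which contradicts the presence of the type $(r,0)$.
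\end{proof}

\begin{proposition}\label{prop:higher}
The multiplicity of $\cS$ in $\pH^{2g-1+r}(K)$ is at least $c(g-1,r+1)$.
\end{proposition}

\begin{proof}
A tree with $\bV(T)=\bV$ has at least $g-1$ edges. By Lemma \ref{lem:coniveau}, $\cS$ does not occur in $E_1^{g-2,g+r}$. It therefore suffices to find $c(g-1,r+1)$ independent copies of $\cS$ in the kernel of $d_1$ on $E_1^{g-1,g+r}$. They will survive to $E_2=E_\infty$.

If $\bV(T)=\bV$, then every degeneration $T'$ of $T$ has $\bV(T')=\bV$. By (T3), for such trees $\pH^{g+r}(t_*\Q_{X_T})$ is the local system of $r$-th cohomology groups of the fibers of $X_T\to P$, shifted by $g$.

Fix a partition of $\bV\setminus\{V_0\}$ into $r+1$ blocks $B_0,\dots,B_r$. Call a separated $\bV$-tree \emph{adapted} if deleting the root vertex leaves $r+1$ branches, labelled by $B_0,\dots,B_r$. An adapted tree is the same as a tuple consisting of a separated $B_i$-tree with a leg for each $i$. The legs become the $r+1$ edges at the root.

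Let $\mathcal{B}=\mathcal{E}^{r+1}/\mathcal{E}$ be the quotient by simultaneous translation. It is an abelian scheme over $P$ isomorphic to $\mathcal{E}^r$. For adapted $T$, record the points of the root elliptic curve over which the branches are attached. This gives a surjective morphism $\phi_T\colon X_T\to\mathcal{B}$ over $P$.

By the K\"unneth formula, the $r$-th cohomology of the fibers of $\mathcal{B}$ contains $\WW^{\otimes r}$, and hence $\Sym^r\WW$. A surjection of smooth projective varieties is injective on cohomology. So pullback along $\phi_T$ embeds $\cS$ in $\pH^{g+r}(t_*\Q_{X_T})$. Summing over the adapted trees gives an injection
\begin{equation*}
\Psi\colon\cS\otimes C_{\mathrm{leg}}(B_0)\otimes\dots\otimes C_{\mathrm{leg}}(B_r)\longrightarrow E_1^{\bullet+r+1,\;g+r}.
\end{equation*}

We claim that $\Psi$ commutes with the differentials, up to the sign from the shift in degree. Let $T$ be adapted, and let $T'$ be a degeneration with one more edge. There are two cases.
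\begin{itemize}[nosep]
\item The new edge lies in a branch. Then $T'$ is adapted and $\phi_T$ restricts to $\phi_{T'}$. These terms make up the differential of the tensor product.
\item The new edge comes from splitting the root vertex. Then at least two of the $r+1$ attaching points have collided. So $\phi_T$ maps $X_{T'}$ into an abelian subscheme of $\mathcal{B}$ of relative dimension $r-1$. The fibers of this subscheme have no cohomology of type $(r,0)$. Since $\Sym^r\WW$ is simple, it restricts to zero there. These terms vanish.
\end{itemize}
This proves the claim.

By Lemma \ref{lem:trees}, the lowest degree of the tensor product is $\sum_i(|B_i|-1)=g-r-2$, and the cocycles in this degree form a space of dimension $\prod_i(|B_i|-1)!$. Thus $\Psi$ produces that many independent copies of $\cS$ in the kernel of $d_1$ on $E_1^{g-1,g+r}$. Different partitions have disjoint sets of adapted trees, so their contributions are independent. The sum of $\prod_i(|B_i|-1)!$ over all partitions counts the permutations of $g-1$ letters with $r+1$ cycles.
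\end{proof}

\section{Top-degree cohomology of $\Mod_g(\ell)$}

The space $\cM_g[\ell]$ is an aspherical complex manifold of dimension $3g-3$ with fundamental group $\Mod_g(\ell)$. By Poincar\'e duality, $\hh^i(\Mod_g(\ell);\Q)$ is dual to $\hh_c^{6g-6-i}(\cM_g[\ell])$. Applying Theorem \ref{thm:C} to $Y=\cM_g$ shows that the limits $\beta_i(g)$ exist and that
\begin{equation}\label{eq:beta}
\beta_i(g)=\frac{\chi\bigl(\pH^{6g-6-i}(K)\bigr)}{|\Sp_{2g}(\Field_3)|}.
\end{equation}
We also need the Euler characteristics $\chi(\Sp_2(\Z))=-1/12$ and $\chi(\Sp_4(\Z))=-1/1440$; see Harder \cite{Har71}. The varieties $\cA_1[3]$ and $\cA_2[3]$ have odd dimensions $1$ and $3$. So if a small splitting $\bV$ has $k_1$ members of genus $1$ and $k_2$ of genus $2$, then
\begin{equation}\label{eq:chi}
\chi(\cP_\bV)=\Bigl(\frac{|\Sp_2(\Field_3)|}{12}\Bigr)^{k_1}\Bigl(\frac{|\Sp_4(\Field_3)|}{1440}\Bigr)^{k_2}.
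\end{equation}
The group $\Sp_{2g}(\Field_3)$ acts transitively on the splittings of this type. Their number is
\begin{equation}\label{eq:count}
\frac{|\Sp_{2g}(\Field_3)|}{k_1!\,k_2!\,|\Sp_2(\Field_3)|^{k_1}\,|\Sp_4(\Field_3)|^{k_2}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $i=4g-5$ in Equation \ref{eq:beta}, so that $6g-6-i=2g-1$. Proposition \ref{prop:lowest} and Equations \ref{eq:chi} and \ref{eq:count} give
\begin{equation}\label{eq:sum}
\beta_{4g-5}(g)=\sum_{k_1+2k_2=g}\frac{(k_1+k_2-1)!}{k_1!\,k_2!}\cdot\frac{1}{12^{k_1}\,1440^{k_2}}.
\end{equation}
This is the coefficient of $x^g$ in the series \ref{eq:log}. We have
\begin{equation*}
1-\frac{x}{12}-\frac{x^2}{1440}=(1-\alpha_+x)(1-\alpha_-x),\qquad\alpha_\pm=\frac{1\pm\sqrt{7/5}}{24}.
\end{equation*}
So the coefficient equals $(\alpha_+^g+\alpha_-^g)/g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
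Equation \ref{eq:beta} shows that $\beta_i(g)$ exists and is rational. By Proposition \ref{prop:lowest}, it vanishes unless $2g-1\leq6g-6-i\leq3g-3$, that is, unless $3g-3\leq i\leq4g-5$. Equation \ref{eq:sum} shows that it is positive for $i=4g-5$. It remains to prove Equation \ref{eq:lower}, whose right side is positive.

Let $1\leq r\leq g-2$. By Lemma \ref{lem:geometric} and Proposition \ref{prop:vanishing}, every composition factor of $\pH^{2g-1+r}(K)$ has nonnegative Euler characteristic. So we get a lower bound by keeping only the factors $\cS(\bV,V_0,r)$. These are pairwise non-isomorphic: the support determines $\bV$, and since $r\geq1$ the monodromy determines $V_0$. The local system $\Sym^r\WW$ has rank $r+1$, so
\begin{equation*}
\chi\bigl(\cS(\bV,V_0,r)\bigr)=(r+1)\,\chi(\cP_\bV).
\end{equation*}
Each $\bV$ has $g$ possible roots. Proposition \ref{prop:higher} and Equations \ref{eq:beta}--\ref{eq:count}, with $k_1=g$ and $k_2=0$, now give
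\begin{equation*}
\beta_{4g-5-r}(g)\geq\frac{g\,(r+1)\,c(g-1,r+1)}{g!\;12^g}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The group $\Mod_g$ has finitely many orbits of simplices in $\cC_g$. Given a simplex, there is a nonseparating curve that belongs to it or is disjoint from all of its curves. The Dehn twist about this curve stabilizes the simplex, and its image in $G_\ell$ has order $\ell$. So each $\Mod_g$-orbit of simplices breaks into at most $|G_\ell|/\ell$ orbits of $\Mod_g(\ell)$. The target of the map is therefore negligible. By Theorem \ref{thm:A}, the dimension of the source is asymptotic to a positive multiple of $|G_\ell|$.
\end{proof}

\section{Numerical results}

Equation \ref{eq:sum} gives the following values.
\begin{equation*}
\renewcommand{\arraystretch}{2}
\begin{array}{c|ccccc}
g&2&3&4&5&6\\\hline
\beta_{4g-5}(g)&\dfrac1{240}&\dfrac{13}{51840}&\dfrac{71}{4147200}&\dfrac{31}{24883200}&\dfrac{47}{497664000}
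\end{array}
\end{equation*}

Harer--Zagier \cite{HZ86} proved that $\chi(\Mod_g)=\zeta(1-2g)/(2-2g)$. Euler characteristics are multiplicative in finite covers, so Theorem \ref{thm:B} implies that
\begin{equation*}
\sum_{i=3g-3}^{4g-5}(-1)^i\beta_i(g)=\frac{\zeta(1-2g)}{2-2g}.
\end{equation*}
For $g=2$ this reads $\beta_3(2)=1/240$, which is an independent check of Theorem \ref{thm:A}. For $g=3$ the right side is $1/1008$, and we obtain all of the limits:
\begin{equation*}
\beta_6(3)=\frac{451}{362880},\qquad\beta_7(3)=\frac{13}{51840},\qquad\beta_i(3)=0\text{ otherwise.}
\end{equation*}

\begin{remark}
The bound in Theorem \ref{thm:FP} is also a coefficient of a logarithm. The Steinberg module of $\Sp_{2h}(\Field_p)$ has dimension $p^{h^2}$, and Euler's product formula gives
\begin{equation*}
-\log\sum_{h\geq0}\frac{p^{h^2}}{|\Sp_{2h}(\Field_p)|}(-x)^h=-\log\prod_{i\geq1}\Bigl(1-\frac{x}{p^{2i}}\Bigr)=\sum_{g\geq1}\frac{x^g}{g\,(p^{2g}-1)}.
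\end{equation*}
In the series \ref{eq:log}, the normalized dimensions of the finite Steinberg modules are replaced by the Euler characteristics of $\Sp_2(\Z)$ and $\Sp_4(\Z)$. The former tend to zero as $p$ grows, while the latter are constant. This accounts for the gap between Theorem \ref{thm:FP} and Theorem \ref{thm:A}.
\end{remark}

\end{document}
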